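\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\p}{\partial}
\newcommand{\BH}{\mathrm{BH}}
\newcommand{\hyp}{\mathrm{hyp}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

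\begin{document}

\title[ALG instantons and Einstein smooth structures]{ALG gravitational instantons and Einstein metrics on infinitely many smooth structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed simply connected topological $4$-manifold can have infinitely many smooth structures which admit Einstein metrics. This happens on $k\CP^2\#(k+32)\overline{\CP}{}^2$ for all large $k\equiv-1 \pmod{32}$. The metrics have negative scalar curvature, and the smooth structures are distinguished by Seiberg-Witten invariants. The main analytic step is a gluing theorem which closes a cusp of a hyperbolic $4$-manifold with an ALG gravitational instanton.
\end{abstract}

\maketitle

\section{Introduction}

Two notions are central to this paper.

\begin{definition}
A Riemannian metric $g$ is \emph{Einstein} if $\Ric_g$ is a constant multiple of $g$. A smooth structure on a closed topological $4$-manifold is called \emph{Einstein} if it admits an Einstein metric. Smooth structures are counted up to diffeomorphism.
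\end{definition}

\begin{definition}
An \emph{ALG gravitational instanton} is a complete non-flat hyperk\"ahler $4$-manifold which is asymptotic, at a polynomial rate, to a flat $T^2$-bundle over a flat $2$-dimensional cone.
\end{definition}

Hein \cite{Hein} constructed ALG gravitational instantons from rational elliptic surfaces. Chen-Viaclovsky-Zhang \cite{CVZ} proved a Torelli theorem for those of order $2$ by gluing them into collapsing K3 surfaces. Here we glue one of these spaces into a cusp of a real hyperbolic manifold. We use the resulting metrics to decide whether a topological $4$-manifold can have infinitely many Einstein smooth structures.

Whether a smooth $4$-manifold admits an Einstein metric is not determined by its homeomorphism type \cite{LeB96,Kot}. K\"ahler-Einstein metrics give simply connected topological $4$-manifolds with arbitrarily large finite numbers of Einstein smooth structures \cite{Sal,BK}. They cannot give infinitely many, since surfaces of general type with fixed Chern numbers form a bounded family \cite{Gie}. Finiteness also holds for Einstein metrics with bounded Einstein constant, bounded diameter and volume bounded below \cite{CN}. The Dehn fillings of Anderson and Bamler \cite{And06,Bam} escape both restrictions, but only finitely many of these fillings of a given manifold have the same homeomorphism type \cite[Proposition~3.9]{And06}. The positive Einstein metrics found recently in \cite{Ozu,BL} live on standard connected sums. See \cite{And10,LeB26} for surveys of the subject.

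\subsection{Einstein smooth structures}
Our main result is that finiteness fails.

\begin{theorem}\label{t:main}
For every sufficiently large $k\equiv-1\pmod{32}$, there are infinitely many pairwise non-diffeomorphic closed smooth $4$-manifolds homeomorphic to
\[
k\CP^2\#(k+32)\overline{\CP}{}^2,
\]
each of which has a nonzero Seiberg-Witten invariant and admits a metric with $\Ric_g=-3g$.
\end{theorem}

This will be proved in Section~\ref{s:proof}. A complex surface with this homeomorphism type is of general type, so by \cite{Gie} all but finitely many of these manifolds admit no complex structure.

\subsection{ALG bubbles from hyperbolic cusps}
In Section~\ref{s:models} we describe a simply connected ALG gravitational instanton $(Y,g^Y)$. Its cross-section at infinity is the flat $T^2$-bundle over the circle whose monodromy is a quarter turn. We will use it to close cusps with the same cross-section. A \emph{slope} on a flat $3$-torus is a primitive element of its first homology, up to sign.

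\begin{definition}\label{d:adm}
Let $K,m\geq1$. A \emph{$(K,m)$-configuration} consists of a complete hyperbolic $4$-manifold $N$ of volume at most $Km$, a compact subset $N_0$, and an isometric involution $\iota$ preserving $N_0$. We require that $N\setminus N_0$ is a disjoint union of embedded horoball cusps, and that the injectivity radius is at least $1/K$ on $N_0$. Each component of $\p N_0$ must be of one of the following types, where $T=\CC/b\ZZ[i]$, $b\in[1/K,K]$ and $\ell\in[m/K,Km]$.
\begin{enumerate}
\item[(a)] The quotient of $\RR\times T$ by $(x,V)\mapsto(x+\ell,iV)$. The involution $\iota$ preserves this component and acts on it by $V\mapsto V+b(1+i)/2$.
\item[(b)] The product $(\RR/\ell\ZZ)\times T$, with the slope $\RR/\ell\ZZ$.
\item[(c)] A flat $3$-torus of diameter at most $K$, with a slope of length at least $m$.
\end{enumerate}
The collection of slopes must be $\iota$-invariant. The \emph{filling} $M$ is obtained from $N_0$ by attaching a truncated copy of $Y$ to each component of type (a), and $D^2\times T^2$ to each other component, with $\p D^2$ glued to the slope. We require that $M$ has an orientation which agrees with the complex orientation on every copy of $Y$.
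\end{definition}

\begin{theorem}\label{t:gluing}
For each $K$ there is $m_0$ such that the filling of any $(K,m)$-configuration with $m\geq m_0$ admits a metric with $\Ric_g=-3g$. As $m\to\infty$, suitable rescalings of these metrics around each copy of $Y$ converge to $(Y,g^Y)$.
\end{theorem}

The proof is contained in Sections~\ref{s:linear} and~\ref{s:perturbation}. Two features matter for Theorem~\ref{t:main}. First, $Y$ kills the whole fundamental group of its cusp, including the short loops which survive every long Dehn filling. Second, there is no upper bound on the slopes of type (c), so a single $N$ has infinitely many Einstein fillings.

\subsection{Relation to earlier work}
For cusps of type (b) and (c) we use the model metric of \cite{And06}, and our norms on tubes of type (c) follow Bamler \cite{Bam}. The linear estimate rests on a Weitzenb\"ock formula which involves only the curvature of $\Lambda^+$. This half of the curvature stays bounded on a hyperk\"ahler bubble. It also governs Biquard's obstruction to desingularization \cite{Biq} and the rigidity theorem of Fine-Krasnov-Singer \cite{FKS}.

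The hyperbolic manifolds of Section~\ref{s:blocks} are based on Martelli's description of a hyperbolic $4$-manifold as a complement of Lagrangian tori in a product of surfaces \cite{Mar}. Prescribing cusps by gluing blocks is an idea of Kolpakov-Martelli \cite{KM}. Distinguishing surgeries on Lagrangian tori by the formula of Morgan-Mrowka-Szab\'o \cite{MMS} is a standard method; see for example \cite{FPS}.

\section{The model Einstein structures}\label{s:models}

In this section we describe the two model spaces and the linearized Einstein operator.

\subsection{The ALG model}
Let $\ZZ_4$ act on $\CC\times(\CC/\ZZ[i])$ by $(t,V)\mapsto(it,iV)$, and put $U=t^3=\rho e^{i\theta}$. The subset $\{t\neq0\}$ of the quotient is the flat space
\begin{equation}\label{e:cone}
\cC=\{(\rho,\theta,V)\}/\big((\rho,\theta,V)\sim(\rho,\theta+\tfrac{3\pi}2,iV)\big),\qquad g^{\cC}=|dU|^2+|dV|^2 .
\end{equation}
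This is the standard ALG model with $(\beta,\tau)=(\frac34,i)$ in \cite{CVZ}. We write $\omega_T=\frac i2dV\wedge d\bar V$.

The quotient has two singular points of type $\frac14(1,1)$, at $V=0$ and $V=(1+i)/2$, and one of type $A_1$. In the minimal resolution, the proper transform of $\{t=0\}$ is a $(-1)$-curve meeting two $(-4)$-curves and one $(-2)$-curve. Contract it, and then contract the image of the $(-2)$-curve. The result is a smooth surface $Y$. The function $u=t^4$ is an elliptic fibration $Y\to\CC$, whose only singular fiber is a pair of tangent spheres $C_1\cup C_2$. Since $Y$ retracts onto this fiber, it is simply connected and $\chi(Y)=3$.

On the resolution, $\Omega=dU\wedge dV$ vanishes only along the two contracted curves, to orders $2$ and $1$. So it is a holomorphic volume form on $Y$. Rotation of $t$ gives a holomorphic $S^1$-action on $Y$. Translation of $V$ by $(1+i)/2$ gives an involution $\iota$ which preserves $\Omega$ and exchanges $C_1$ and $C_2$.

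\begin{proposition}\label{p:ALG}
There is a complete hyperk\"ahler metric $g^Y$ on $Y$, invariant under $S^1$ and $\iota$, such that $\iota$ preserves the hyperk\"ahler triple and $|\nabla^k(g^Y-g^{\cC})|=O(\rho^{-n})$ for all $k$ and $n$.
\end{proposition}

\begin{proof}
This is one of the metrics of \cite{Hein}. We recall the construction in order to obtain the symmetry and the decay.

The line bundle of the two sections $V=0$ and $V=(1+i)/2$ is relatively ample, so it has a Hermitian metric of positive curvature near $u^{-1}(0)$. Over $u\neq0$ it has a metric whose curvature is a positive multiple of $\omega_T$. Patch the two potentials with a cut-off function of $|u|$, average over $S^1$ and $\iota$, and rescale. This gives an invariant closed $(1,1)$-form which is positive near $u^{-1}(0)$, positive on all fibers, and equal to $\omega_T$ for large $|u|$.

Add the pull-back of a rotation-invariant area form on $\CC$ which is large on the patching region and equals $\frac i2dU\wedge d\bar U$ near infinity. We obtain an invariant K\"ahler form $\omega_0$ which agrees with that of $g^{\cC}$ near infinity. By changing the area form on a large annulus, we arrange that $\int_Y(\omega_0^2-\frac12\Omega\wedge\bar\Omega)=0$.

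Under this condition, the equation $(\omega_0+i\p\bar\p\psi)^2=\frac12\Omega\wedge\bar\Omega$ has a K\"ahler solution with $|\nabla^k\psi|=O(\rho^{-k-\epsilon})$ for some $\epsilon>0$ and all $k\geq 0$. This is \cite[Theorem~1.1]{TY} together with \cite[Propositions~2.6 and~2.9]{Hein}; compare \cite[Section~7.4]{CVZ}. The solution is unique by the maximum principle, so it is invariant.

Let $\psi_0$ be the fiberwise average of $\psi$ on the end. The fibers have fixed size, so $|\psi-\psi_0|$ is bounded by $C_k\sup|\nabla^k\psi|$ on each fiber, for every $k$. Thus $\psi-\psi_0$ decays faster than any power of $\rho$, and so do its derivatives. Since $(\p\bar\p\psi_0)^2=0$, the equation gives the same decay for $\Delta\psi_0$. Finally, $\p\bar\p\psi_0=\frac14(\Delta\psi_0)\,dU\wedge d\bar U$.
\end{proof}

\subsection{The linearized operator}
For a metric $g$ on an oriented $4$-manifold, let $\Delta_L$ be the Lichnerowicz Laplacian on symmetric $2$-tensors, and put $L=\Delta_L+6$. Let $\lambda_+$ be the largest eigenvalue of $R_+=W^++\frac{\scal}{12}$ on $\Lambda^+$.

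\begin{lemma}\label{l:W}
There is a universal constant $C$ such that every compactly supported $h$ satisfies
\[
\int\langle Lh,h\rangle\geq\int\Big(2\min(3,-\lambda_+)-C|\Ric_g+3g|\Big)|h|^2 .
\]
\end{lemma}

\begin{proof}
The operator preserves the splitting into trace and trace-free parts, and $L(fg)=(\nabla^*\nabla f+6f)g$. Identify the trace-free tensors with $\Lambda^-\otimes\Lambda^+$. Up to zeroth order terms bounded by $C|\Ric_g+3g|$, we have
\[
L=\nabla^*\nabla-2W^--2W^++\tfrac{\scal}{6}=\big(\nabla^*\nabla-2W^-+\tfrac{\scal}3\big)-2R_+ .
\]
The anti-self-dual part of the curvature of $\Lambda^+$ is the trace-free Ricci tensor. So, up to terms of the same size, the operator in parentheses is the Hodge Laplacian on anti-self-dual $2$-forms with values in $\Lambda^+$. This Laplacian is nonnegative.
\end{proof}

\begin{lemma}\label{l:kernel}
Let $h$ be an $\iota$-invariant solution of $\Delta_Lh=0$ on $(Y,g^Y)$ with $|h|=O(\rho^{-\delta})$. Assume that $\delta>\frac23$, or that $\delta>0$ and $h$ is $S^1$-invariant. Then $h=0$.
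\end{lemma}

\begin{proof}
Elliptic estimates at scale $\rho$ on local covers give $|\nabla^kh|=O(\rho^{-k-\delta})$. As in the proof of Proposition~\ref{p:ALG}, $h$ differs from its fiberwise average by a rapidly decaying tensor. The average is harmonic for $g^{\cC}$ up to a rapidly decaying error.

The holonomy of $\cC$ acts on symmetric $2$-tensors with eigenvalues $\pm1$. Hence, in a parallel frame, fiberwise constant harmonic tensors are sums of the modes
\begin{equation}\label{e:modes}
1,\qquad\log\rho,\qquad\rho^{\pm j}e^{ij\theta},\quad j\in\tfrac23\ZZ\setminus\{0\}.
\end{equation}
For an $S^1$-invariant tensor only integers $j$ occur. Under either assumption we conclude that $|h|=O(\rho^{-4/3})$, so $h\in L^2$.

The trace of $h$ is harmonic and tends to zero, so it vanishes. Write $h=\sum\alpha_i\otimes\omega_i$, where $(\omega_i)$ is the hyperk\"ahler triple and the $\alpha_i$ are anti-self-dual. On a hyperk\"ahler manifold $\Delta_L$ acts on each $\alpha_i$ as the Hodge Laplacian, by the computation in Lemma~\ref{l:W}. So $\alpha_i$ is $L^2$ harmonic, hence closed.

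The integral of $\alpha_i$ over a fiber is zero by the decay. By $\iota$-invariance its integrals over $C_1$ and $C_2$ are equal, so both vanish and $\alpha_i$ is exact. Integrating radially outward from a fixed cross-section gives a bounded primitive. The level sets of $\rho$ have volume $O(\rho)$, so Stokes' theorem yields $\int|\alpha_i|^2=-\int\alpha_i\wedge\alpha_i=0$.
\end{proof}

The last step is a special case of the Hodge theory in \cite{HHM} and \cite[Section~7.1]{CVZ}.

\subsection{The toral black hole}
On $(1,\infty)\times\RR\times\RR^2$ consider
\[
g_{\BH}=\frac{dr^2}{q}+q\,d\phi^2+r^2g_{\RR^2},\qquad q=r^2-\frac1r .
\]
Its curvature operator is diagonal. The sectional curvature is $-1+r^{-3}$ on the $(r,\phi)$-plane and on $\RR^2$, and $-1-\frac12r^{-3}$ on the mixed coordinate planes. Therefore
\begin{equation}\label{e:BH}
\Ric=-3g_{\BH},\qquad\lambda_+=-(1-r^{-3}).
\end{equation}
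For large $r$, the metric differs from $g_{\hyp}=r^{-2}dr^2+r^2(d\phi^2+g_{\RR^2})$ by $O(r^{-3})$, with all derivatives. If $\rho$ is the distance to $\{r=1\}$ and $\theta=\frac32\phi$, then
\begin{equation}\label{e:tip}
g_{\BH}=d\rho^2+\rho^2d\theta^2+g_{\RR^2}+O(\rho^2)\qquad\text{as }\rho\to0,
\end{equation}
where the $k$-th derivative of the error is $O(\rho^{2-k})$. So the metric closes up smoothly if $\phi$ has period $4\pi/3$, and has cone angle $3\pi/2$ if $\phi$ has period $\pi$.

\section{Approximate metrics and weighted estimates}\label{s:linear}

Fix a $(K,m)$-configuration with $m$ large. In this section and the next, constants depend only on $K$ and on the number of derivatives.

\subsection{Tubes and caps}
For a boundary component of type (a), put $R=\ell/\pi$. For the other types, let $R$ be $3/(4\pi)$ times the length of the slope. Write the metric of the component as $R^2(d\phi^2+g_{\RR^2})$, with $\p_\phi$ in the direction of $\p_x$ or of the slope. The cusp is then a quotient of $(\{r\leq R\},g_{\hyp})$, and the same deck group acts isometrically on $g_{\BH}$.

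In types (b) and (c), the quotient of $g_{\BH}$ on $\{1\leq r\leq R\}$ is a smooth metric on $D^2\times T^2$. In type (a), the leading term of \eqref{e:tip} is the cone \eqref{e:cone}, rescaled so that its torus has side $b/R$. This side is comparable to $1/m$. Rescale $g^Y$ by the same factor, and use the coordinates $(\rho,\theta,V)$ to regard $g_{\BH}$ as a metric on $Y\setminus u^{-1}(0)$.

Put $\rho_0=m^{-0.99}$. Let $g_0$ be the metric on $Y$ which is the rescaled $g^Y$ for $\rho\leq\rho_0$, is $g_{\BH}$ for $\rho\geq2\rho_0$, and interpolates by a cut-off function of $\rho/\rho_0$. It is invariant under $S^1$ and $\iota$. In all three types we call $\{r\leq R\}$ the \emph{tube}. The filling $M$ is the union of $N_0$ and the tubes.

Define $s=\min(1,\rho+1/m)$ on each copy of $Y$, and $s=1$ elsewhere. Fix $\alpha\in(0,1)$. We write $[h]_k(x)$ for the scale-invariant $C^{k,\alpha}$-norm of $h$ on a ball around $x$ whose radius is a small fixed multiple of $s(x)$, computed on a local cover. In particular it controls $s^j|\nabla^jh|$ for $j\leq k$. By Proposition~\ref{p:ALG} and \eqref{e:tip},
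\begin{equation}\label{e:g0}
[\Ric_{g_0}+3g_0]_k+|R_+|\leq C_k\quad\text{for }\rho\leq2\rho_0,
\end{equation}
and $g_0$ is Einstein elsewhere.

A \emph{cap metric} is an $\iota$-invariant metric $g_0+h_1$ on $Y$ with $[h_1]_k\leq C_km^{-1.95}$ for all $k$. Choose one for each component of type (a). Let $\chi_0$ be a cut-off function equal to $1$ on $[0,\frac12]$ and to $0$ near $1$. Define $\hat g$ to be the hyperbolic metric on $N_0$, and
\[
\hat g=g_{\hyp}+\chi_0(r/R)(g_*-g_{\hyp})
\]
on each tube, where $g_*$ is the cap metric or $g_{\BH}$. The involution $\iota$ extends to an isometry of $(M,\hat g)$.

We will solve the Einstein equation twice, first on $Y$ and then on $M$. The two cases are treated together.
\begin{enumerate}
\item[(I)] The space is $(Y,g_0)$, tensors are invariant under $S^1$ and $\iota$, $\delta=0.01$, and $w=m$.
\item[(II)] The space is $(M,\hat g)$, tensors are invariant under $\iota$, and $\delta=0.7$. We put $w=R/r$ on tubes of type (a) and (b), and $w=1$ elsewhere.
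\end{enumerate}
Denote the metric by $g$ in both cases. Set $e=m^{-1.9}s^{-2}$, and interpret $r^{-3}$ as $0$ on $N_0$. From \eqref{e:BH}, \eqref{e:g0} and $|\nabla\log r|^2_{g_{\BH}}=1-r^{-3}$, we have
\[
|\Ric_g+3g|\leq Ce,\qquad\lambda_+\leq-(1-r^{-3})+Ce,\qquad|\nabla\log w|^2\leq1-r^{-3}+Ce .
\]
Apply Lemma~\ref{l:W} to $wh$, and use $\int\langle L(wh),wh\rangle=\int w^2\langle Lh,h\rangle+\int|\nabla w|^2|h|^2$. The result is
\begin{equation}\label{e:energy}
\int(1-r^{-3})w^2|h|^2\leq\int w^2\langle Lh,h\rangle+C\int e\,w^2|h|^2 .
\end{equation}
Near the center of a tube of type (a) or (b), the torus $T$ has area comparable to $m^{-2}$, so
\begin{equation}\label{e:mass}
\int_{\{\rho\leq\rho_1\}}w^2\leq C\rho_1^2\qquad\text{for }1/m\leq\rho_1\leq 2 .
\end{equation}

\subsection{Weighted spaces}
We cover the space by cells $D$ of three kinds, and define two norms on each cell.

A \emph{core cell} is the set $\{r\leq2\}$ in a copy of $Y$. On it we put
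\[
\|h\|_{\fA,D}=\sup_D s^{\delta}[h]_2,\qquad\|f\|_{\fB,D}=m^{2\delta}\sup_D s^{2+\delta}[f]_0 .
\]

A \emph{long cell} is an entire tube of type (c). Let $\cA$ be the space of tensors $r^2\sum a_{ij}dx^idx^j$, where $(x^i)$ are Euclidean coordinates for $d\phi^2+g_{\RR^2}$ and $(a_{ij})$ is constant, symmetric and trace-free. These tensors change the flat structure of the cusp. Let $\chi_1(r)$ be $0$ for $r\leq2$ and $1$ for $r\geq3$, and let $\zeta=r^{-1}+(r/R)^{1/2}$. We put
\[
\|h\|_{\fA,D}=\inf_{A\in\cA}\Big(|A|_{g_{\hyp}}+\sup_D\zeta^{-1}[h-\chi_1A]_2\Big),\qquad\|f\|_{\fB,D}=\sup_D\zeta^{-1}[f]_0 .
\]

The \emph{ordinary cells} are the balls of radius $\frac1{10}$ around a maximal $\frac1{10}$-separated subset of the remaining region. On them we put
\[
\|h\|_{\fA,D}=\|w\|_{L^2(D)}\sup_D[h]_2,\qquad\|f\|_{\fB,D}=\|w\|_{L^2(D)}\sup_D[f]_0 .
\]
The factor $\|w\|_{L^2(D)}$ is comparable to $\min(r,m)$ in case (I), and to $1$ in case (II).

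The Banach spaces $\fA$ and $\fB$ consist of the invariant tensors for which $\|h\|_{\fA}^2=\sum_D\|h\|_{\fA,D}^2$, respectively $\|f\|_{\fB}^2=\sum_D\|f\|^2_{\fB,D}$, is finite. Let $D'$ denote the $\frac1{10}$-neighborhood of $D$. Each $D'$ meets a bounded number of cells.

\subsection{Local estimates}
On an ordinary cell, the Schauder estimate and the mean value inequality give
\begin{equation}\label{e:local}
\|h\|_{\fA,D}\leq C\big(\|Lh\|_{\fB,D'}+\|wh\|_{L^2(D')}\big).
\end{equation}

\begin{lemma}\label{l:core}
The estimate \eqref{e:local} also holds for invariant tensors on a core cell.
\end{lemma}

\begin{proof}
By the Schauder estimate it suffices to bound $s^\delta|h|$ on the $\frac1{20}$-neighborhood of $D$. Suppose that along a sequence this supremum is $1$, attained at $x_j$, while the right side of \eqref{e:local} tends to zero. Interior estimates show that $m\to\infty$ and $s(x_j)\to0$. Rescale the metric by $s(x_j)^{-2}$, normalize $h$ to have norm $1$ at $x_j$, and pass to a subsequence.

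If $ms(x_j)$ is bounded, the limit is a nonzero solution of $\Delta_Lh=0$ on $(Y,g^Y)$, up to scale. It is $O(\rho^{-\delta})$ and has the symmetries of case (I) or (II). This contradicts Lemma~\ref{l:kernel}.

If $ms(x_j)\to\infty$, the torus fibers collapse. Unwrapping them, we obtain a nonzero fiberwise constant harmonic tensor on $\cC$ with $|h|\leq\rho^{-\delta}$ for all $\rho>0$. This contradicts \eqref{e:modes}, because $\delta\notin\frac23\ZZ$.
\end{proof}

\begin{lemma}\label{l:long}
There is a constant $\epsilon>0$ such that on every long cell
\[
\|h\|_{\fA,D}\leq C\big(\|Lh\|_{\fB,D'}+\|h\|_{L^2(D'\setminus\{r<\epsilon R\})}\big).
\]
In particular, $C$ and $\epsilon$ are independent of $R$.
\end{lemma}

\begin{proof}
Denote the sum in parentheses by $\Theta$. For fixed $\epsilon$, the region $\{r\geq2\epsilon R\}$ has bounded geometry, so $[h]_2\leq C_\epsilon\Theta$ there. The torus $T^3$ acts isometrically on $D$. Write $h=\bar h+h^\perp$, where $\bar h$ is the average. This splitting commutes with $L$.

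The boundary torus has bounded diameter. So every element of $T^3$ is the time-one flow of a Killing field $X$ with $|X|+|\nabla X|\leq Cr/R$. It follows that $|h^\perp|\leq C(r/R)\sup[h^\perp]_2$ on each orbit. If $\epsilon$ is small, this term can be absorbed in the weighted Schauder estimate on $\{r\leq2\epsilon R\}$. Hence $[h^\perp]_2\leq C\zeta\Theta$.

On $\{r\leq R/2\}$, the tensor $\bar h$ solves a system of ordinary differential equations determined by $g_{\BH}$ alone. In the natural orthonormal frame, with $t=\log r$, the operator is
\[
-\p_t^2-3\p_t+P
\]
up to coefficients of size $O(r^{-3})$. The constant symmetric matrix $P$ equals $0$ on $\cA$, $4$ on the mixed components $dr\,dx^i$, and $6$ on the remaining two components. So the indicial roots are
\[
0,\quad1,\quad\tfrac12(-3+\sqrt{33})\qquad\text{and}\qquad-3,\quad-4,\quad\tfrac12(-3-\sqrt{33}).
\]
Consider $L$ on $T^3$-invariant $L^2$ tensors on the complete black hole. By Lemma~\ref{l:W} and \eqref{e:BH}, it has no kernel and is bounded below by $1$ outside a compact set. Being self-adjoint, it is invertible.

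Cut off $L\bar h$ beyond $r=R/2$, and write it as $f_1+f_2$ with $[f_1]_0\leq C\Theta r^{-1}$ and $[f_2]_0\leq C\Theta(r/R)^{1/2}$. Since $-1$ and $\frac12$ are not indicial roots, variation of constants solves $Lh_i=f_i$ outside a fixed compact set, with the same bounds. After cutting off these solutions, we remove the compactly supported error with the $L^2$ inverse. The correction is $O(\Theta r^{-3/2})$. We obtain $h'$ with $[h']_2\leq C\zeta\Theta$ such that $v=\bar h-h'$ solves $Lv=0$ for $r\leq R/2$.

Extend $v$ as a solution to the complete black hole. It has an expansion
\[
v=\sum_\lambda r^\lambda c_\lambda+O(r^{-1}),
\]
where $\lambda$ runs over the three nonnegative roots and $c_\lambda$ lies in the corresponding eigenspace of $P$. If all $c_\lambda$ vanish, then $v\in L^2$, so $v=0$. The space of smooth invariant solutions is finite-dimensional and independent of $R$. So $\sum|c_\lambda|$ controls both the remainder and the size of $v$ on compact sets. Evaluating on $\{R/4\leq r\leq R/2\}$ now gives $\sum R^\lambda|c_\lambda|\leq C\Theta$. Since $c_0\in\cA$, and $(r/R)^\lambda\leq\zeta$ for $\lambda\geq1$, the lemma follows.
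\end{proof}

\subsection{The global estimate}

\begin{proposition}\label{p:linear}
In both cases, for large $m$, the operator $L:\fA\to\fB$ is invertible and $\|L^{-1}\|\leq C$.
\end{proposition}

\begin{proof}
Summing the squares of the local estimates gives
\[
\|h\|_{\fA}^2\leq C\|Lh\|_{\fB}^2+C\int_Zw^2|h|^2,
\]
where $Z$ is the complement of the sets $\{r<\epsilon R\}$ in the long cells. By \eqref{e:mass}, the sets $\{\rho\leq\rho_1\}$ in tubes of type (a) and (b) contribute at most $C\rho_1^{2-2\delta}\|h\|_{\fA}^2$ to the integral. For a small fixed $\rho_1$ this can be absorbed. On the rest of $Z$, the function $1-r^{-3}$ has a positive lower bound, so we can use \eqref{e:energy}.

By \eqref{e:mass}, the integral of $s^{-2-2\delta}w^2$ over a core cell is at most $Cm^{2\delta}$. Long cells have bounded volume. Therefore
\[
\int w^2|Lh||h|\leq C\|Lh\|_{\fB}\|h\|_{\fA},\qquad\int e\,w^2|h|^2\leq Cm^{2\delta-1.9}\|h\|_{\fA}^2 .
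\]
Since $2\delta<1.9$, we conclude that $\|h\|_{\fA}\leq C\|Lh\|_{\fB}$ for large $m$.

The operator $L$ is self-adjoint and Fredholm on invariant $L^2$ tensors. In case (I), this holds because it is bounded below by $1$ outside a compact set. By \eqref{e:local}, an invariant $L^2$ tensor with $Lh\in\fB$ belongs to $\fA$. So the kernel is trivial, and surjectivity follows.
\end{proof}

\section{Perturbation to Einstein metrics}\label{s:perturbation}

We use the Bianchi gauge. Let $B_gh=-\Div_gh+\frac12d\tr_gh$, and let $\delta_g^*$ be the symmetrized covariant derivative on $1$-forms. Define
\[
\Phi(h)=\Ric_{g+h}+3(g+h)+\delta^*_{g+h}B_gh=\Phi(0)+\tfrac12Lh+\mathcal N(h).
\]
The derivative of $\Phi$ at $0$ is $\frac12L$, so $\mathcal N$ vanishes to second order.

\begin{lemma}\label{l:nonlinear}
If $m^\delta\|h\|_{\fA}$ and $m^\delta\|h'\|_{\fA}$ are sufficiently small, then
\[
\|\mathcal N(h)-\mathcal N(h')\|_{\fB}\leq Cm^{3\delta}\big(\|h\|_{\fA}+\|h'\|_{\fA}\big)\|h-h'\|_{\fA}.
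\]
\end{lemma}

\begin{proof}
Pointwise, $[\mathcal N(h)-\mathcal N(h')]_0\leq Cs^{-2}([h]_2+[h']_2)[h-h']_2$. This proves the estimate on ordinary cells, and also on core cells because $s^{-\delta}\leq m^\delta$.

On a long cell we must gain a factor of $\zeta$. For small $A\in\cA$, the metric $g_{\hyp}+A$ is hyperbolic and $B_{g_{\hyp}}A=0$. Hence the second derivative $D^2\Phi_h(k,k')$ vanishes when $g=g_{\hyp}$ and $h,k,k'\in\cA$. For $r\geq3$, our metric differs from $g_{\hyp}$ by $O(\zeta)$. Moreover, any tensor differs from an element of $\cA$ by $O(\zeta)$ times its norm. Since $\Phi$ is a smooth function of the $2$-jets of $g$ and $h$, we get
\[
[D^2\Phi_h(k,k')]_0\leq C\zeta\|k\|_{\fA,D}\|k'\|_{\fA,D}.
\]
For $r\leq3$ the same bound holds because $\zeta\geq\frac13$.
\end{proof}

\begin{proposition}\label{p:perturb}
There is $c>0$ with the following property, in both cases (I) and (II). If $m$ is large and $\|\Ric_g+3g\|_{\fB}\leq c\,m^{-3\delta}$, then there is a smooth $h\in\fA$ such that
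\[
\Ric_{g+h}=-3(g+h),\qquad\|h\|_{\fA}\leq C\|\Ric_g+3g\|_{\fB}.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{p:linear} and Lemma~\ref{l:nonlinear}, the contraction mapping principle gives a solution of $\Phi(h)=0$ with the stated bound. It is smooth by elliptic regularity. Put $g'=g+h$ and $\xi=B_gh$. It remains to show that $\xi=0$.

Applying $B_{g'}$ to the equation gives $\nabla^*\nabla\xi=\Ric_{g'}(\xi)$. Also,
\[
|\Ric_{g'}+3g'|=|\delta_{g'}^*\xi|\leq C\|h\|_{\fA}s^{-2-\delta}\leq Cc\,m^{-\delta}s^{\delta-2}.
\]
Both $\xi$ and $\nabla\xi$ are square integrable, so
\begin{equation}\label{e:gauge}
\int\big(|\nabla\xi|^2+3|\xi|^2\big)\leq Cc\,m^{-\delta}\int s^{\delta-2}|\xi|^2 .
\end{equation}
On the other hand, every function $f$ satisfies
\[
\int s^{\delta-2}f^2\leq C\int(|\nabla f|^2+f^2).
\]
On $\{1/m\leq\rho\leq1\}$, this follows by integrating $\rho^{\delta-1}f^2\,d\rho$ by parts along rays, since the inner boundary term has the favorable sign. The region $\{\rho\leq1/m\}$ is then controlled by the Poincar\'e inequality on a fixed compact subset of $(Y,g^Y)$. Taking $f=|\xi|$ and comparing with \eqref{e:gauge}, we obtain $\xi=0$.
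\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:gluing}]
First consider case (I). By \eqref{e:g0},
\[
\|\Ric_{g_0}+3g_0\|_{\fB}\leq Cm^{0.02}\rho_0^{2.01}\leq Cm^{-1.96}.
\]
Proposition~\ref{p:perturb} gives an Einstein metric $g_0+h_1$ on $Y$ with $\|h_1\|_{\fA}\leq Cm^{-1.96}$. Then $[h_1]_2\leq Cm^{-1.95}$, and elliptic regularity gives the same bound for every $[h_1]_k$. So $g_0+h_1$ is a cap metric. On the cells which meet $\{R/2\leq r\leq R\}$, the factor $\|w\|_{L^2(D)}$ is comparable to $m$. Summing over these cells,
\begin{equation}\label{e:tail}
\Big(\sum_D\sup_D[h_1]_2^2\Big)^{1/2}\leq Cm^{-2.96}.
\end{equation}

Now build $\hat g$ from these Einstein cap metrics, and consider case (II). The tensor $\Ric_{\hat g}+3\hat g$ is supported in the sets $\{R/2\leq r\leq R\}$. Since $N$ has volume at most $Km$, these sets meet at most $Cm$ cells. Cutting off $g_{\BH}-g_{\hyp}$ contributes $O(m^{-3})$ on each cell. Together with \eqref{e:tail}, this gives
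\[
\|\Ric_{\hat g}+3\hat g\|_{\fB}\leq Cm^{-2.5}.
\]
Here $3\delta=2.1$, so Proposition~\ref{p:perturb} applies and gives an Einstein metric $\hat g+h$ on $M$. The convergence to $(Y,g^Y)$ follows from $[h]_2+[h_1]_2\leq Cm^{-1.8}$.
\end{proof}

\section{Hyperbolic building blocks}\label{s:blocks}

In this section we construct the hyperbolic manifolds to which Theorem~\ref{t:gluing} will be applied.

\subsection{The polytope}
There is a right-angled hyperbolic $4$-polytope $P^4$ of finite volume with ten facets and five ideal vertices \cite{PV,Mar}. The pairs of facets which do not meet form the Petersen graph, and every automorphism of this graph is induced by an isometry. We fix small symmetric horoball neighborhoods of the ideal vertices. Their cross-sections are Euclidean cubes.

Label the reflections in the facets by $a_j,b_j$, with $j\in\ZZ_5$, so that the commuting pairs are
\begin{equation}\label{e:cox}
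(a_j,a_{j+1}),\qquad(b_j,b_{j+1}),\qquad(a_i,b_j)\ \text{ for }i\neq2j .
\end{equation}
Let $\Pi$ be the regular right-angled pentagon, with sides labeled cyclically by $\ZZ_5$. Following Martelli \cite{Mar}, we identify $P^4$ with the complement in $\Pi\times\Pi$ of the five disjoint squares
\[
(\text{side }2j)\times(\text{side }j).
\]
Indeed, by \eqref{e:cox}, truncating $P^4$ at its ideal vertices and truncating $\Pi\times\Pi$ along these squares give simple polytopes with the same face lattice. Barycentric subdivision gives a piecewise linear identification which is equivariant under the automorphism
\begin{equation}\label{e:aut}
a_j\mapsto b_j,\qquad b_j\mapsto a_{-j}.
\end{equation}
In dimension $4$, this determines the manifolds built below up to diffeomorphism.

\subsection{The block}
Four copies of $\Pi$, reflected around the common vertex of sides $2$ and $3$, form an octagon. Four of its sides have label $0$. Double the octagon along the other four sides, which we call \emph{seams}. The result is a sphere $S$ with four boundary circles $\p_1,\dots,\p_4$, numbered so that a seam joins $\p_i$ to $\p_{i+1}$, with indices modulo $4$.

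Let $S_j\subset S$ be the union of the sides with label $j$. Then $S_0=\p S$, each of $S_1$ and $S_4$ consists of two seams, and $S_2$ and $S_3$ are simple closed curves.

The surface $S$ has three commuting reflections. The first, $\kappa_0$, exchanges the two octagons. The reflection $\kappa_1$ preserves each octagon and the circles $\p_1,\p_3$. The reflection $\kappa_2$ preserves each octagon and the circles $\p_2,\p_4$. Put $t_1=\kappa_0\kappa_1$ and $t_2=\kappa_0\kappa_2$. Then $t_1$ rotates each of $\p_1,\p_3$ by a half turn and exchanges $\p_2$ with $\p_4$. The same holds for $t_2$ with odd and even indices interchanged. The maps $\kappa_1,\kappa_2,t_1,t_2$ all send label $j$ to $-j$.

Define
\[
Q=S\times S,\qquad Q^\circ=Q\setminus\bigcup_{j\in\ZZ_5}S_{2j}\times S_j .
\]
Then $Q^\circ$ is a hyperbolic manifold with totally geodesic boundary, tiled by $64$ copies of $P^4$. Its boundary components are the parts of $\p_i\times S$ and $S\times\p_i$ lying in $Q^\circ$. We call these the \emph{$x$-face} and the \emph{$y$-face} of index $i$.

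The removed set consists of sixteen tori and eight annuli. The torus $\p_i\times\p_j$ is called the \emph{corner} $(i,j)$. It is \emph{odd} if both $i$ and $j$ are odd. Each annulus is the product of a seam with $S_2$ or $S_3$. For each seam, one annulus ends on $x$-faces and one ends on $y$-faces. We denote by $\mu$ the meridian of an annulus, and by $\gamma$ its circle factor, pushed off the seam.

By \eqref{e:aut}, the maps
\[
\Psi(x,y)=(\kappa_1y,x),\qquad\iota=(t_1,t_1),\qquad(t_1,t_2),\qquad(t_2,t_1)
\]
are isometries of $Q^\circ$. The involution $\iota$ commutes with all of them.

\subsection{Attaching the blocks}
Let $m\equiv3\pmod4$ with $m\geq7$. Take copies $Q_0,\dots,Q_m$ of $Q$. Glue $Q_{j-1}$ to $Q_j$ along the four $x$-faces if $j$ is odd, and along the four $y$-faces if $j$ is even. We call this the $j$-th \emph{interface}. All gluing maps are the identity, with three exceptions:
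\begin{itemize}
\item at interfaces $1$ and $3$, the $x$-face of index $1$ is glued by $(t_1,t_2)$;
\item at interface $2$, the $y$-face of index $1$ is glued by $(t_2,t_1)$.
\end{itemize}
Finally, identify $Q_m$ with $Q_0$ by $\Psi:Q_m\to Q_0$. The $m$ copies of $Q^\circ$ then form a complete hyperbolic manifold $N$ with an isometric involution $\iota$, and $\chi(N)=m\chi(S)^2=4m$.

The chosen horoballs define $N_0$. The volume of $N$ is proportional to $m$. Since $N$ covers a fixed orbifold, the injectivity radius on $N_0$ is bounded below independently of $m$.

\begin{lemma}\label{l:corners}
The corners give four cusps of type (a), made up of the odd corners, and three cusps of type (b). They consist of $m$ and $4m$ corners, respectively.
\end{lemma}

\begin{proof}
Each corner contributes the product of a fixed square torus with a fixed interval. Interfaces $1$ and $3$ exchange the corners $(1,1)$ and $(1,3)$, and interface $2$ exchanges $(1,1)$ and $(3,1)$. Their composition exchanges $(1,3)$ and $(3,1)$, and $\Psi$ undoes this. So each odd corner returns to itself after $m$ blocks. The return map has the same linear part as $\Psi$, which is a quarter turn. The involution $\iota$ translates both circles by half their length. These cusps are of type (a).

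The other twelve corners keep their labels at each interface, and $\Psi$ permutes them in three cycles:
\begin{gather*}
(1,2)\to(4,1)\to(1,4)\to(2,1),\qquad(3,2)\to(4,3)\to(3,4)\to(2,3),\\
(2,2)\to(4,2)\to(4,4)\to(2,4).
\end{gather*}
Only the first cycle meets the exceptional faces. It does so six times, and each time the torus is translated by half of its diagonal. These translations cancel and $\Psi^4=1$, so all three return maps are the identity.
\end{proof}

The remaining cusps come from the annuli. At interface $j$, the two annuli belonging to the seam from $\p_i$ to $\p_{i+1}$ form a torus. We denote the corresponding cusps by
\[
D_j^{12},\quad D_j^{23},\quad D_j^{34},\quad D_j^{41}.
\]
For $j=1,2,3$ there is an exception. The four annuli belonging to the two seams which end on $\p_1$ form a single torus, since $t_2^2=1$. So $D_j^{12}$ and $D_j^{41}$ are replaced by one cusp $D_j$.

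All these cusps have $3$-torus cross-sections of bounded diameter. We complete $\mu,\gamma$ to a basis of the first homology by a loop $\lambda$ which runs once along the annuli.

The involution $\iota$ exchanges $D_j^{12}$ with $D_j^{41}$, and $D_j^{23}$ with $D_j^{34}$. It preserves $D_1,D_2,D_3$. On each of these three it preserves the orientation and the direction of $\lambda$, so it multiplies $\mu$ and $\gamma$ by the same sign. Hence it preserves every slope in their span.

\section{Proof of the main theorem}\label{s:proof}

Let $M^\circ$ be the compact manifold obtained from $N_0$ by filling the seven cusps of Lemma~\ref{l:corners} as in Definition~\ref{d:adm}. Its boundary consists of the $3$-tori coming from the annuli.

\subsection{The fundamental group}
We first find what remains of the fundamental group of a block once the copies of $Y$ are attached.

\begin{lemma}\label{l:block}
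Let $\bar G$ be the quotient of $\pi_1(Q^\circ)$ by the normal closure of the groups of the four odd corners.
\begin{enumerate}
\item The image in $\bar G$ of a face of odd index is abelian. It is generated by the two circles of either corner of the face which is not odd. For an $x$-face, these circles agree up to sign with $\mu$ and $\gamma$, in this order, for either annulus ending on the face.
\item The quotient $A$ of $\bar G$ by the two faces of index $1$ is abelian, and each face of index $3$ surjects onto it. The automorphism of $A$ induced by $\Psi$ exchanges the suitably oriented classes $\mu$ and $\gamma$ of the $x$-face of index $3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a base tile at the corner $(1,1)$ which is preserved by $\Psi$. The group $G=\pi_1(Q^\circ)$ consists of the words in $a_1,\dots,a_4,b_1,\dots,b_4$ with an even number of letters from each of the sets
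\[
\{a_1,a_4\},\quad\{a_2\},\quad\{a_3\},\quad\{b_1,b_4\},\quad\{b_2\},\quad\{b_3\}.
\]
By \eqref{e:cox}, $E=\langle a_2,a_3,b_2,b_3\rangle$ is isomorphic to $\ZZ_2^4$. Put $c=a_2a_3$, $d=b_2b_3$ and $E_0=\{1,c,d,cd\}$. The sixteen corner groups are the conjugates of $\langle a_1a_4,b_1b_4\rangle$ by $E$. The odd ones are the conjugates by $E_0$.

Each of $a_1,a_4,b_1,b_4$ commutes with one of $a_2,a_3$ and with one of $b_2,b_3$. Explicitly, conjugation by $a_2$ and by $b_2$ sends $(a_1,a_4,b_1,b_4)$ to
\begin{equation}\label{e:conj}
(a_1,\ ca_4c,\ cb_1c,\ b_4)\qquad\text{and}\qquad(a_1,\ da_4d,\ b_1,\ db_4d),
\end{equation}
respectively. So the $E_0$-conjugates of these four letters generate a normal subgroup $G'$ of the group generated by all eight. It contains $G$ with index $4$.

For $g\in E_0$, the elements $ga_1g$ and $gb_1g$ generate $G'/G$ and normalize the corresponding odd corner group. Thus this corner group has the same normal closure in $G$ and in $G'$. Killing the odd corner groups therefore amounts to setting
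\[
ga_1g=ga_4g=:u_g,\qquad gb_1g=gb_4g=:v_g\qquad(g\in E_0)
\]
in $G'$. The group $\bar G$ consists of the words with an even number of $u$'s and an even number of $v$'s. The letters $a_1,a_4$ commute with $b_1,b_4$. Conjugating these relations by means of \eqref{e:conj}, we find that
\begin{equation}\label{e:uv}
u_g\text{ commutes with }v_{g'}\text{ whenever }gg'\neq cd .
\end{equation}

The group of the $x$-face of index $1$ is $G\cap\langle a_1,a_4,b_1,b_2,b_3,b_4\rangle$. Its image consists of even words in $u_1,u_d,v_1,v_d$. By \eqref{e:uv}, the image is generated by the commuting elements $u_1u_d$ and $v_1v_d$. By \eqref{e:conj}, these are the two circles of the corners $(1,2)$ and $(1,4)$, up to sign. For the two annuli, $(\mu,\gamma)$ equals
\[
\big((a_4b_2)^2,(b_1b_3)^2\big)\qquad\text{and}\qquad\big((a_1b_3)^2,(b_4b_2)^2\big).
\]
Both pairs map to $(u_1u_d,v_1v_d)$. The other odd faces are obtained by conjugating by $c$ and applying \eqref{e:aut}. This proves (1).

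The groups of the two faces of index $1$ are normalized by $u_1$ and $v_1$. As before, killing them amounts to setting $u_1=u_c=u_d$ and $v_1=v_c=v_d$. By \eqref{e:uv}, every $u_g$ then commutes with every $v_{g'}$. So $A$ is abelian and generated by $u_1u_{cd}$ and $v_1v_{cd}$. These are the classes $\mu=u_cu_{cd}$ and $\gamma=v_cv_{cd}$ of the $x$-face of index $3$. The automorphism \eqref{e:aut} exchanges $u$ with $v$ and $c$ with $d$, which proves (2).
\end{proof}

For positive integers $n$ and $p$, choose the following slopes:
\begin{equation}\label{e:slopes}
\begin{array}{c|c|c|c}
D_1&D_3&D_5^{23}&\text{all other }D_j^{12},\ D_j^{23}\\ \hline
p\mu+\gamma&(p+1)\mu+\gamma&(n+1)\mu-n\gamma&p\mu+\lambda
\end{array}
\end{equation}
On $D_j^{41}$ and $D_j^{34}$ we take the images of these slopes under $\iota$. The orientations of $\mu$ and $\gamma$ in the first three columns are fixed in the next proof, independently of $n$ and $p$. Let $M_{n,p}$ be the result of filling $M^\circ$ along these slopes. Its boundary is the cross-section of $D_2$.

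\begin{proposition}\label{p:pi1}
We have $\pi_1(M_{n,p})\cong\ZZ_2^2$. The induced surjection $\pi_1(M^\circ)\to\ZZ_2^2$ is independent of $n$ and $p$, and kills all the classes $\mu$ and $\gamma$.
\end{proposition}

\begin{proof}
Put $H=\pi_1(M_{n,p})$. It is the quotient of $\pi_1(N)$ by the slopes and by the full groups of the cusps of type (a). In particular, Lemma~\ref{l:block} applies to the image of every block.

\emph{Step 1: the faces of index $1$ die.} The corners $(1,2)$ of the blocks $Q_0,\dots,Q_3$ are parallel tori in one cusp, and the gluing maps preserve their two circle factors. By Lemma~\ref{l:block}(1), we can orient $\mu$ and $\gamma$ in $D_1$ and in $D_3$ so that both pairs are conjugate in $H$ to this pair of circles. The vectors $(p,1)$ and $(p+1,1)$ generate $\ZZ^2$, so this torus has trivial image in $H$. The same cusp contains the corners $(1,2)$ and $(2,1)$ of every block. By Lemma~\ref{l:block}(1) again, every face of index $1$ has trivial image.

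\emph{Step 2: the blocks die.} The image of each block is now a quotient of $A$. Connect the blocks through their faces of index $3$. These faces are glued by the identity and surject onto $A$, so all blocks have the same image, with the same generators $\mu$ and $\gamma$.

The loop through the corners $(3,3)$ crosses only faces of index $3$. So conjugation by it acts on this image through $\Psi$, and exchanges $\mu$ and $\gamma$ for the orientations of Lemma~\ref{l:block}(2). But this loop lies in a cusp of type (a), so it is trivial in $H$. Hence $\mu=\gamma$. We use these orientations in $D_5^{23}$. Its slope then gives $\mu=1$, so every block has trivial image.

\emph{Step 3: the dual graph.} Let $\Gamma$ be the graph with a vertex for each block and four edges for each interface. By Step 2, $H$ is the quotient of $\pi_1(\Gamma)$ by the images of the filling relations. The slopes in the first three columns of \eqref{e:slopes} have trivial image. A slope $p\mu+\lambda$, or its image under $\iota$, identifies two edges of one interface with consecutive indices.

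So the four edges of each interface are identified, except for the edges of index $1$ at interfaces $1,2,3$ and the edge of index $3$ at interface $5$. Call these $f_1,f_2,f_3,f_5$, and call the edge at interface $m$ by the name $z$. The remaining edges form a spanning tree.

Following the corners as in Lemma~\ref{l:corners}, the cusps of type (a) which start at $(1,1)$, $(1,3)$, $(3,1)$, $(3,3)$ in $Q_0$ give the relators
\[
f_1f_3z,\qquad f_1f_2f_5z,\qquad f_2f_3z,\qquad f_5z .
\]
The three slopes of type (b) give
\[
(f_1f_3z\,f_2z)^2,\qquad(f_5z\,z)^2,\qquad z^4 .
\]
The first four relators eliminate $f_3$ and $f_5$, and give $f_1=f_2$ and $f_1^2=1$. The others then reduce to $(f_1z)^2=z^2=1$. Hence $H\cong\ZZ_2^2$. None of these relators depends on $n$ or $p$.
\end{proof}

\subsection{A symplectic filling}

\begin{proposition}\label{p:symp}
Let $M_\mu$ be obtained from $M^\circ$ by filling every boundary component along $\mu$. Then $M_\mu$ has a symplectic form for which the core tori of these fillings are Lagrangian. It induces the complex orientation on each copy of $Y$.
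\end{proposition}

\begin{proof}
Filling along $\mu$ puts the annuli back. So $M_\mu$ is obtained from the union of the $Q_j$ by removing neighborhoods of the corners and attaching copies of $Y$ and $D^2\times T^2$.

Let $\nu$ be the area form of $S$. Near each boundary circle write $\nu=dy\wedge d\vartheta$, where $y\geq0$ is a function of the distance to the circle and $\vartheta\in\RR/\ZZ$. Choose a closed $1$-form $\eta$ on $S$ which equals $(-1)^id\vartheta$ near $\p_i$. This is possible because the four periods sum to zero. By averaging, we may assume that $\kappa_0,\kappa_1,\kappa_2$ all send $\eta$ to $-\eta$. Then $t_1$ and $t_2$ preserve $\nu$ and $\eta$, and $\eta$ restricts to zero on the seams.

Use subscripts for pull-backs from the two factors of $Q$. On $Q_j$ define
\[
\omega=\epsilon_1\nu_1+\epsilon_2\nu_2+\eta_1\wedge\eta_2,
\]
where $(\epsilon_1,\epsilon_2)=(+,+),(-,+),(-,-),(+,-)$ for $j\equiv0,1,2,3\pmod4$. This form is closed, and $\omega^2=2\epsilon_1\epsilon_2\nu_1\wedge\nu_2$. With $\epsilon_1y_1$ or $\epsilon_2y_2$ as the normal coordinate, the forms fit together smoothly across each interface. Moreover,
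\[
\Psi^*(\nu_1+\nu_2+\eta_1\wedge\eta_2)=\nu_1-\nu_2+\eta_1\wedge\eta_2 .
\]
This is the form on $Q_m$, because $m\equiv3\pmod4$. So $\omega$ is symplectic away from the corners. It vanishes on every annulus.

Consider a cycle of $l$ corners, where $l=m$ or $l=4m$. Near it use the local coordinates $U=\epsilon_1y_1+i\epsilon_2y_2$ and $V=\vartheta_1-i\vartheta_2$. After conjugating both if necessary,
\[
\omega=\Rea(dU\wedge dV)+\omega_T .
\]
The changes between such coordinates are isometries preserving both summands. So, with $U=\rho e^{i\theta}$, a punctured neighborhood of the cycle is given by the identification
\begin{equation}\label{e:ident}
(\rho,\theta,V)\sim(\rho,\theta+l\pi/2,\,i^{-l}V).
\end{equation}
No translation term appears. For $l=m$ we choose the origin of $V$ at a fixed point, and for $l=4m$ we use Lemma~\ref{l:corners}.

Put $\beta=\Rea(e^{i\theta}dV)$, so that $\omega=\omega_T+d(\rho\beta)$. For functions $f$ and $k$ of $\rho$,
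\[
\big(\omega_T+d(f\beta)+k\,d\rho\wedge d\theta\big)^2=2(ff'+k)\,d\rho\wedge d\theta\wedge\omega_T .
\]
Start with $f=\rho$ and $k=0$. Moving inward, first make $k$ positive, and then let $f$ decrease monotonically to $0$. The form stays symplectic, and becomes the sum of $\omega_T$ and an area form on the base.

If $l=m$, then $i^{-l}=i$, and rescaling $\theta$ turns \eqref{e:ident} into \eqref{e:cone}. This is the identification which we use to attach $Y$. On the end of $Y$, the K\"ahler form $\omega_0$ from the proof of Proposition~\ref{p:ALG} is also the sum of $\omega_T$ and an area form on the base. Interpolating between the two area forms extends $\omega$ over $Y$. If $l=4m$, the same argument extends it over $D^2\times T^2$ by a product form. These changes take place away from the annuli.
\end{proof}

We orient $M^\circ$ by this symplectic form.

\begin{lemma}\label{l:numbers}
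For large $m$, every closed Dehn filling of $M^\circ$ has Euler characteristic $4m+12$ and signature $-8$.
\end{lemma}

\begin{proof}
The Euler characteristic is $\chi(N)+4\chi(Y)$. By Novikov additivity, the signature does not depend on the slopes. So we can compute it as $\frac1{12\pi^2}\int(|W^+|^2-|W^-|^2)$ for a metric $\hat g$ of Section~\ref{s:linear} with $h_1=0$.

Outside the four sets $\{\rho\leq2\rho_0\}$, every point is fixed by a local orientation-reversing isometry, so the integrand vanishes. The sets $\{\rho_0\leq\rho\leq2\rho_0\}$ have bounded curvature, and their volume tends to zero. On $(Y,g^Y)$ we have $W^+=0$. The Gauss-Bonnet boundary term vanishes on $\cC$, so $\frac1{8\pi^2}\int_Y|W^-|^2=\chi(Y)=3$. Hence each copy of $Y$ contributes $-2+o(1)$ as $m\to\infty$. The signature is an integer, so it equals $-8$.
\end{proof}

\subsection{Seiberg-Witten invariants}
Recall that a closed oriented $4$-manifold with $b^+>1$ has only finitely many spin$^c$ structures with nonzero Seiberg-Witten invariant. We use two further results.

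\begin{theorem}[Taubes \cite{Tau1,Tau2}]\label{t:Taubes}
Let $(X,\omega)$ be a closed symplectic $4$-manifold with $b^+>1$ and canonical spin$^c$ structure $\fs_\omega$. Then $\SW(\fs_\omega)=\pm1$. If $a\in H^2(X;\ZZ)$ satisfies $\SW(\fs_\omega+a)\neq0$ and $a\cdot[\omega]=0$, then $a=0$.
\end{theorem}

\begin{theorem}[Morgan-Mrowka-Szab\'o \cite{MMS}]\label{t:MMS}
Let $Z$ be a compact oriented $4$-manifold with $\p Z=T^3$ and $b^+(Z)>1$. For a primitive class $\sigma\in H_1(T^3;\ZZ)$, let $Z(\sigma)$ be the filling along $\sigma$. Let $\fs$ be a spin$^c$ structure on $Z$ whose determinant line bundle is trivial on $\p Z$. Then, with compatible homology orientations, the sum of the Seiberg-Witten invariants of $Z(\sigma)$ over all extensions of $\fs$ is a linear function of $\sigma$.
\end{theorem}

Let $X^\circ\to M^\circ$ be the fourfold cover given by Proposition~\ref{p:pi1}. Suppose it has $l$ boundary tori. For primitive classes $\sigma_1,\dots,\sigma_l$ on them, let $X(\sigma_1,\dots,\sigma_l)$ be the closed filling. The classes $\mu$ and $\gamma$ lift, and $X(\mu,\dots,\mu)$ is a fourfold cover of $M_\mu$. By Lemma~\ref{l:numbers} and Novikov additivity, every filling satisfies
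\begin{equation}\label{e:numbers}
\chi=16m+48,\qquad b^+-b^-=-32,\qquad b^+=8m+7+b_1 .
\end{equation}
Removing a core torus lowers $b^+$ by at most $3$, so the hypotheses on $b^+$ in both theorems hold.

By Proposition~\ref{p:symp}, $X(\mu,\dots,\mu)$ is symplectic with Lagrangian core tori. Let $\fs_0$ be the restriction of its canonical spin$^c$ structure to $X^\circ$. The first Chern class vanishes on a Lagrangian torus, so the determinant of $\fs_0$ is trivial on $\p X^\circ$. Define
\[
F(\sigma_1,\dots,\sigma_l)=\Big(\sum_{\fs|_{X^\circ}=\fs_0}\SW_{X(\sigma_1,\dots,\sigma_l)}(\fs)\Big)^2 .
\]
The square removes the dependence on the homology orientation.

\begin{lemma}\label{l:poly}
The function $F$ is the restriction of a polynomial which is homogeneous of degree $2$ in each $\sigma_i$. Moreover, $F(\mu,\dots,\mu)=1$.
\end{lemma}

\begin{proof}
Fill all boundary tori but the $i$-th, and call the result $Z$. Apply Theorem~\ref{t:MMS} to each extension of $\fs_0$ to $Z$. Only finitely many of the resulting linear functions are nonzero, since each is determined by three fixed fillings. So $F$ is a quadratic form in $\sigma_i$ when the other classes are fixed. A quadratic form on $\ZZ^3$ is determined linearly by its values at six fixed primitive vectors. Interpolating in one variable at a time proves the first claim.

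On $X(\mu,\dots,\mu)$, an extension of $\fs_0$ differs from $\fs_\omega$ by an integer combination $a$ of the duals of the core tori. These tori are Lagrangian, so $a\cdot[\omega]=0$. By Theorem~\ref{t:Taubes}, the sum is $\pm1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}
Write $k=8m+7$, so that $m\equiv3\pmod4$. By Section~\ref{s:blocks} and Proposition~\ref{p:symp}, there is a constant $K$, independent of $m$, with the following property. Any $\iota$-invariant choice of slopes of length at least $m$ on $\p M^\circ$ makes $N$ a $(K,m)$-configuration. Fix $m$ large enough for Theorem~\ref{t:gluing} and Lemma~\ref{l:numbers}.

\emph{Choice of $n$.} Evaluate $F$ at the classes $x\mu+y\gamma$ on the lifts of $D_5^{23}$, their images under $\iota$ on the lifts of $D_5^{34}$, and $\mu$ on all other tori. By Lemma~\ref{l:poly}, the result is a homogeneous polynomial $F_0(x,y)$ with $F_0(1,0)=1$. It vanishes on only finitely many lines. So we can fix $n$ such that $F_0(n+1,-n)\neq0$ and the slope $(n+1)\mu-n\gamma$ has length at least $m$.

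\emph{The homeomorphism type.} Fill the boundary of $M_{n,p}$ along one of the three slopes
\begin{equation}\label{e:last}
2p\mu+\gamma,\qquad(2p+1)\mu+\gamma,\qquad(2p+1)\mu+2\gamma .
\end{equation}
Call the resulting closed manifold $M_p$. By Proposition~\ref{p:pi1}, $\pi_1(M_p)=\ZZ_2^2$. Its universal cover $X_p$ is the filling of $X^\circ$ along the lifted slopes.

We can choose the slope in \eqref{e:last} so that $X_p$ is not spin. Indeed, the universal cover of $M_{n,p}$ has at most one spin structure. If it has none, any choice works. Otherwise, on a boundary torus, this structure differs from the translation-invariant one by a class $\xi\in H^1(T^3;\ZZ_2)$. It extends over the filling along $\sigma$ exactly when $\xi(\sigma)=1$. The three slopes in \eqref{e:last} sum to zero modulo $2$, so $\xi$ vanishes on at least one of them. We choose that one.

Now $X_p$ is simply connected with odd intersection form. By \eqref{e:numbers}, it has $b^+=k$ and $b^-=k+32$. By Freedman's theorem \cite{Fre}, it is homeomorphic to $k\CP^2\#(k+32)\overline{\CP}{}^2$.

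\emph{The Einstein metrics.} The slopes \eqref{e:slopes} and \eqref{e:last} form an $\iota$-invariant collection. For large $p$ they all have length at least $m$. By Theorem~\ref{t:gluing}, $M_p$ has a metric with $\Ric_g=-3g$, and we pull it back to $X_p$.

\emph{The smooth structures.} The slopes on the lifts of $D_5^{23}$ and $D_5^{34}$ are independent of $p$. Every other slope, divided by $p$, converges to a nonzero multiple of $\mu$. By Lemma~\ref{l:poly} and the choice of $n$, the value of $F$ at the slopes of $X_p$ grows like a positive power of $p$. Hence
\[
\sum_{\fs}|\SW_{X_p}(\fs)|\longrightarrow\infty\qquad\text{as }p\to\infty .
\]
This sum is finite for each $p$, and is invariant under orientation-preserving diffeomorphisms. Since the signature is nonzero, every diffeomorphism between two of the $X_p$ preserves orientation. So the $X_p$ represent infinitely many diffeomorphism types. \qed

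\subsection{Final remarks}
For fixed $k$, the Einstein metrics on the $X_p$ have volume bounded below, because they are uniformly close to a fixed hyperbolic metric over $N_0$. Their diameters tend to infinity, as \cite{CN} requires. We have not estimated the smallest $k$ to which the argument applies. The method gives only negative Einstein constants, and we do not know whether an analogue of Theorem~\ref{t:main} holds for positive ones.

\end{document}
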